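\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\cA{\mathcal A}\def\cZ{\mathcal Z}\def\cP{\mathcal P}
\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\ep{\varepsilon}\def\om{\omega}\def\bk{\mathbf k}
\def\gp{\mathfrak p}\def\dd{\textup{d}}
\DeclareMathOperator{\card}{card}

\begin{document}

\title{Non-vanishing of finite multiple zeta values in all large weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zagier's dimension conjecture predicts that there is a non-zero finite
multiple zeta value in every weight other than $1$, $2$ and $4$. Seki proved
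this assuming that there are infinitely many regular primes. We prove it
unconditionally in all sufficiently large weights. In fact, the upper density
of the primes $p$ that divide all the multiple harmonic sums of weight exactly
$w$ tends to $0$ as $w\to\infty$. This follows from a theorem of Ball--Rivoal
type: the elements $(B_{p-k}\bmod p)_p$, with $k$ in any given arithmetic
progression of odd integers, span a $\Q$-vector space of infinite dimension,
even after restriction to an arbitrary set of primes of positive upper
density. The proof expands a sum of Bernoulli polynomials in several variables
along an irrational direction.
\medskip

\noindent{\sc R\'esum\'e.}
Nous montrons qu'il existe une valeur z\^eta multiple finie non nulle en tout
poids assez grand. Cela r\'esulte d'un th\'eor\`eme d'ind\'ependance
lin\'eaire pour les \'el\'ements $(B_{p-k}\bmod p)_p$, o\`u $k$ parcourt une
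progression arithm\'etique d'entiers impairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and plan of the article}

A finite multiple zeta value is the sequence of the residues
\begin{equation}\label{eq:mhs}
\zeta_p(k_1,\dots,k_r)=\sum_{0<n_1<\dots<n_r<p}
\frac1{n_1^{k_1}\cdots n_r^{k_r}}\pmod p,
\end{equation}
where $p$ runs through the primes and finitely many primes are disregarded.
Its weight is $k_1+\dots+k_r$. Many relations between these sequences are
known, but it is hard to show that one of them is not zero. The first
unconditional results in positive weight were obtained only very recently, by
Matsusaka~\cite{Ma} and Bachmann~\cite{Ba}. Their theorems leave open the
possibility that all the values of weight prime to $3$ vanish. One expects, on
the contrary, a non-zero value in every weight except $1$, $2$ and $4$
(Conjecture~\ref{conj} in Section~\ref{sec:back}).

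We prove this conjecture with at most finitely many exceptional weights. This
is Theorem~\ref{thm:weights} in Section~\ref{sec:results}. It is deduced in
Section~\ref{sec:cons} from Theorem~\ref{thm:ap}, a linear independence result
for the Bernoulli numbers $B_{p-k}$ modulo $p$, with $k$ in an arithmetic
progression.

Section~\ref{sec:idea} describes the proof of Theorem~\ref{thm:ap} in outline.
The proof starts from a congruence for Bernoulli polynomials, established in
Section~\ref{sec:congr}, from which we build a matrix. We bound the rank of
this matrix modulo $p$ in Section~\ref{sec:matrix}, estimate its denominators
in Section~\ref{sec:arith}, and show in Section~\ref{sec:zero} that it has
full rank in characteristic $0$. That last step uses Philippon's zero
estimate, the only deep result that we need apart from the prime number
theorem. The proof is completed in Section~\ref{sec:proof}, and
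Section~\ref{sec:persp} lists what remains open.

\section{Background}\label{sec:back}

\subsection{The conjecture on weights}
For an infinite set $\cP$ of primes, consider the $\Q$-algebra
$$
\cA_\cP=\prod_{p\in\cP}\F_p\Big/\bigoplus_{p\in\cP}\F_p .
$$
We write $\cA$ when $\cP$ is the set of all primes. Following Kaneko and
Zagier~\cite{KZ}, to an index $\bk=(k_1,\dots,k_r)$ of positive integers one
attaches the element $\zeta_\cA(\bk)\in\cA$ defined by \eqref{eq:mhs}. Let
$\cZ_{\cA,w}$ be the $\Q$-span of the values of weight $w$. Zagier's dimension
conjecture reads
$$
\sum_{w\ge0}\dim_\Q\cZ_{\cA,w}\,X^w=\frac{1-X^2}{1-X^2-X^3}.
$$
The spaces of weight $1$, $2$ and $4$ are known to be zero. In the other
weights, the weakest lower bound contained in this formula is the following.

\begin{conj}\label{conj}
We have $\cZ_{\cA,w}\ne0$ for $w=3$ and for every $w\ge5$.
\end{conj}

Seki~\cite[Proposition~2]{Se} showed that Conjecture~\ref{conj} holds if there
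are infinitely many regular primes; see also the discussion in~\cite{MS}. The
link with Bernoulli numbers is the classical congruence (see~\cite{Ho,KZ})
\begin{equation}\label{eq:double}
\zeta_p(1,k-1)\equiv B_{p-k}\pmod p\qquad(k\ge3\text{ odd},\ p>k+1).
\end{equation}
The element
$$
Z(k)=\Big(\frac{B_{p-k}}k\bmod p\Big)_p\in\cZ_{\cA,k}
$$
is regarded as the finite counterpart of $\zeta(k)$.

\subsection{The first non-vanishing theorems}
Matsusaka~\cite{Ma} proved that $Z(3)$ and $Z(5)$ are not both zero. He
deduced that, for each $N\ge3$, some index with entries in $\{1,2\}$ and
weight in $(N,2N]$ has a non-zero value. His method is to construct a
non-singular rational matrix which, if the theorem were false, would have
small rank modulo many primes. Its determinant would then have too many prime
factors for its size.

With this method Bachmann~\cite{Ba} showed that $Z(3)\ne0$. Since $\cA$ has no
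non-zero nilpotent element, this settles Conjecture~\ref{conj} when $3$
divides $w$. The preprint~\cite{Qu} shows that $p\nmid B_{p-3}$ for more than
a quarter of the primes.\footnote{It also refers to a preprint of
Tuma~\cite{Tu}, which we have not seen. To judge from its title, that work may
overlap with the case $m=1$ of Corollary~\ref{cor:density} below. We claim no
novelty for that case.}

\subsection{The real zeta values}
Ball and Rivoal~\cite{BR} proved that the dimension of the $\Q$-span of
$1,\zeta(3),\zeta(5),\dots,\zeta(s)$ is at least of order $\log s$.
Fischler~\cite{Fi} raised this to $\sqrt{s/\log s}$. We borrow two features of
his proof: the use of many derivatives of one auxiliary function, and
denominators of size $e^{O(n\log s)}$ in place of the customary $e^{O(ns)}$.

To count irrational values, Fischler, Sprang and Zudilin~\cite{FSZ}, building
on ideas of Zudilin and of Sprang, eliminate the unwanted zeta values by
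combining linear forms in which $\zeta(k)$ carries a factor $b^k$, for various
integers $b$. See also \cite{LY} and, for a version with Hankel determinants,
\cite{FLSZ}. This procedure removes only $o(s)$ of the first $s$ values. We
shall have to remove a positive proportion of them, and to that end we replace
the integers $b$ by roots of unity.

\section{The main results}\label{sec:results}

The upper density of a set $\cP$ of primes is
$$
\overline\delta(\cP)=\limsup_{x\to\infty}\frac1x\sum_{p\in\cP,\ p\le x}\log p .
$$
By the prime number theorem, this is the usual upper density of $\cP$ among
the primes.

\begin{Theorem}\label{thm:weights}\leavevmode\newline
{\em i)} There is an integer $w_0$ such that $\cZ_{\cA,w}\ne0$ for every
$w\ge w_0$.

\noindent
{\em ii)} More precisely, let $\mathcal E_w$ be the set of primes $p$ such
that $\zeta_p(\bk)\equiv0\pmod p$ for all indices $\bk$ of weight exactly $w$.
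Then $\overline\delta(\mathcal E_w)\to0$ as $w\to\infty$.
\end{Theorem}

Given integers $m\ge1$ and $s\ge3$ and an odd integer $a$, put
$$
\cK=\cK(m,a,s)=\{k:\ 3\le k\le s,\ k\equiv a\ (\mathrm{mod}\ 2m)\},
\qquad g=\varphi(2m),
$$
where $\varphi$ is Euler's function.

\begin{Theorem}\label{thm:ap}
For each $m\ge1$ there is a constant $c(m)>0$ with the following property. Let
$a$ be odd, let $s\ge3$, and let $\cP$ be a set of primes of upper density
$\delta>0$. Then the images in $\cA_\cP$ of $1$ and of the $Z(k)$, $k\in\cK$,
span a $\Q$-vector space of dimension at least
$$
c(m)\left(\frac{\delta\,s^{1/g}}{\log s}\right)^{1/2}.
$$
\end{Theorem}

In particular, every arithmetic progression of odd integers contains
infinitely many $k$ for which $Z(k)\notin\Q$. For example, infinitely many of
$Z(5),Z(9),Z(13),\dots$ are linearly independent over $\Q$. For $m=1$ the bound
has the same shape as Fischler's, and the proof needs only one variable. The
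point of the theorem is the case $m>1$, which is what
Theorem~\ref{thm:weights} requires.

\section{Consequences of Theorem~\ref{thm:ap}}\label{sec:cons}

\begin{Corollary}\label{cor:density}
The primes $p$ such that $B_{p-k}\equiv0\pmod p$ for all $k\in\cK(m,a,s)$ form
a set $E(m,a,s)$ of upper density at most $c(m)^{-2}s^{-1/g}\log s$.
\end{Corollary}

\begin{proof}
If the upper density is positive, apply Theorem~\ref{thm:ap} to this set. The
dimension in question is $1$.
\end{proof}

\begin{Remark}
By Herbrand's theorem, the corollary gives information on class groups. For
each large prime $p$ outside $E(m,a,s)$, there is a $k\in\cK$ for which the
$k$-th eigenspace of the $p$-part of the class group of $\Q(e^{2\pi i/p})$ is
trivial.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Let $\eta>0$. By Corollary~\ref{cor:density}, we may choose $s_1$ with
$\overline\delta(E(1,1,s_1))\le\eta/2$. There are finitely many pairs $(m,a)$
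of odd integers with $3\le m\le s_1$ and $0<a<2m$. We may therefore choose
$s_2$ so that the union of the corresponding sets $E(m,a,s_2)$ has upper
density at most $\eta/2$. Let $E$ be the union of all these sets and of
$E(1,1,s_1)$, so that $\overline\delta(E)\le\eta$.

Let $w\ge s_2$, and let $p\notin E$ be a prime larger than $s_1+s_2$. There is
an odd $m$ with $3\le m\le s_1$ and $p\nmid B_{p-m}$. As $m$ is odd, there is
an odd $a$ with $0<a<2m$ and $a\equiv w\pmod m$. Since $p\notin E(m,a,s_2)$,
we find an odd $k$ with $3\le k\le s_2$, $k\equiv w\pmod m$ and
$p\nmid B_{p-k}$. Then $(w-k)/m$ is a non-negative integer, and
\eqref{eq:double} gives
$$
\zeta_p(1,k-1)\,\zeta_p(1,m-1)^{(w-k)/m}\not\equiv0\pmod p .
$$
On multiplying out and ordering the summation variables, the left-hand side
becomes a sum of terms $\zeta_p(\bk)$ of weight $w$. Hence
$p\notin\mathcal E_w$. Thus $\overline\delta(\mathcal E_w)\le\eta$ for all
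$w\ge s_2$, which is ii).

For large $w$, infinitely many primes therefore lie outside $\mathcal E_w$.
There are only finitely many indices of weight $w$, so one of them satisfies
$\zeta_p(\bk)\not\equiv0$ for infinitely many $p$. This is i).
\end{proof}

\section{The principle of the proof of Theorem~\ref{thm:ap}}\label{sec:idea}

There is a polynomial $f_p$ of degree $p-1$ whose Taylor expansion at any
small integer is, modulo $p$, the sum of two series. The first has rational
coefficients that do not depend on $p$. The second is
$-\sum_kB_{p-k}x^{k-1}$, whatever the integer. To retain only the terms with
$k\equiv a\pmod{2m}$, one would like to average $f_p(\om^iX)$ over powers of a
root of unity $\om$. This fails, because $\om^iX$ is no longer an integer when
$X$ is one.

We therefore separate the point from the direction. We take linear forms
$\ell_i$ in $g$ variables, with integer coefficients, and a vector $v$ such
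that $\ell_i(v)=\om^i$. For $j\in\Z^g$ we then have
$$
\ell_i(j+\ep v)=\ell_i(j)+\om^i\ep,\qquad \ell_i(j)\in\Z .
$$
A suitable combination $\Phi_p$ of the polynomials $f_p\circ\ell_i$ thus has,
at every point of $\Z^g$ and in the direction $v$, an expansion in which only
the desired Bernoulli numbers occur.

Next we multiply $\Phi_p$ by $n^g$ polynomials of degree $O(n)$, and take $A$
derivatives of each product. The Taylor coefficients of the results form a
matrix with $An^g$ columns and with three properties.
\begin{itemize}
\item Its rank modulo $p$ is $O(pn^{g-1})$, because $f_p$ has degree less than
$p$ (Proposition~\ref{prop:rank}).
\item Its entries have height $e^{O(n\log s)}$, because the multipliers cancel
the poles of the rational series (Proposition~\ref{prop:height}).
\item Its columns are independent in characteristic $0$, because $v$ lies in
no rational hyperplane (Proposition~\ref{prop:zero}).
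\end{itemize}
A non-zero maximal minor is then divisible by a high power of each prime of
$\cP$ up to a bound of order $An$. As in~\cite{Ma,Ba}, we compare this with
its size. The gain is of order $A$ and the loss is of order $\log s$, and $A$
may be taken of order $s^{1/g}$.

From now on $m$, $a$ and $s\ge3$ are fixed. The letters $c_0,c_1,\dots$ denote
positive integers that depend only on $m$.

\section{A congruence for Bernoulli polynomials}\label{sec:congr}

Let $B_n(X)$ be the Bernoulli polynomials. For a prime $p\ge s+3$, put
$$
f_p(X)=B_{p-1}(1)-B_{p-1}(X+1)
=-\sum_{k=2}^{p}\binom{p-1}{k-1}B_{p-k}(1)\,X^{k-1}.
$$
By the theorem of von Staudt and Clausen, the coefficients of $f_p$ are
$p$-integral. For $u\in\Z$, define
$$
H_u(x)=\sum_{0<\nu\le u}\frac{\nu}{(\nu+x)^2}\quad(u\ge0),\qquad
H_u(x)=-\sum_{u<\nu<0}\frac{\nu}{(\nu+x)^2}\quad(u<0).
$$
These functions are characterised by
\begin{equation}\label{eq:H}
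H_0=0,\qquad H_u(x)-H_{u-1}(x)=\frac u{(u+x)^2}\quad(u\in\Z).
\end{equation}

\begin{Lemma}\label{lem:congr}
For $p\ge s+3$ and $|u|<p$, we have in $\F_p[[x]]$
$$
f_p(u+x)\equiv H_u(x)-\sum_{\substack{3\le k\le s\\ k\text{ odd}}}
B_{p-k}\,x^{k-1}\pmod{x^s}.
$$
\end{Lemma}

\begin{proof}
Let $2\le k\le s$. If $k$ is even, then $p-k$ is odd and at least $3$, so
$B_{p-k}(1)=0$. If $k$ is odd, then $B_{p-k}(1)=B_{p-k}$ and
$\binom{p-1}{k-1}\equiv1\pmod p$. This proves the case $u=0$.

The difference equation of the Bernoulli polynomials gives
$f_p(X)-f_p(X-1)=X^{p-2}$ in $\F_p[X]$. For $0<|u|<p$ we have
$$
(u+x)^{p-2}=\frac{u^p+x^p}{(u+x)^2}\equiv\frac u{(u+x)^2}\pmod{x^s},
$$
and for $u=0$ we have $x^{p-2}\equiv0$. The lemma now follows from
\eqref{eq:H}.
\end{proof}

Put $\om=\exp(\pi\sqrt{-1}/m)$ and $\cO=\Z[\om]$. The coordinates of
$$
v=(1,\om,\dots,\om^{g-1})
$$
form a $\Z$-basis of $\cO$. For $0\le i<m$, there is thus a unique linear form
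$\ell_i$ in $t=(t_1,\dots,t_g)$, with integer coefficients, such that
$\ell_i(v)=\om^i$. We have $\ell_0=t_1$. No other $\ell_i$ is proportional to
$t_1$, since $\om^i\notin\Q$ for $0<i<m$. Set
$$
\gamma_i=\om^{i(1-a)},\qquad
\Phi_p(t)=\sum_{i=0}^{m-1}\gamma_i\,f_p(\ell_i(t)).
$$
For a vector $y=(y_0,(y_k)_{k\in\cK})$ and for $j\in\Z^g$, set
\begin{equation}\label{eq:F}
F_j(y;\ep)=y_0\sum_{i=0}^{m-1}\gamma_i\,H_{\ell_i(j)}(\om^i\ep)
-m\sum_{k\in\cK}y_k\,\ep^{k-1}.
\end{equation}

\begin{Lemma}\label{lem:proj}
Let $j\in\Z^g$, let $p\ge s+3$ be a prime larger than all the $|\ell_i(j)|$,
and let $\gp$ be a prime ideal of $\cO$ above $p$. Suppose that $y$ has
integer coordinates and that
\begin{equation}\label{eq:y}
y_k\equiv y_0B_{p-k}\pmod p\qquad(k\in\cK).
\end{equation}
Then $F_j(y;\ep)\equiv y_0\,\Phi_p(j+\ep v)\pmod{\ep^s}$ in $(\cO/\gp)[[\ep]]$.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:congr} with $u=\ell_i(j)$ and $x=\om^i\ep$, multiply by
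$\gamma_i$, and sum over $i$. For odd $k$, the term $-B_{p-k}\ep^{k-1}$
acquires the factor $\sum_{i=0}^{m-1}(\om^2)^{i(k-a)/2}$. As $\om^2$ is a
primitive $m$-th root of unity, this factor is $m$ if $k\equiv a\pmod{2m}$,
and $0$ otherwise.
\end{proof}

\section{A matrix and its rank modulo $p$}\label{sec:matrix}

Let $A$ and $h$ be positive integers with $A+h\le s$, and let $n\ge1$ be an
integer. Put $J=\{0,1,\dots,(g+2)n\}^g$. Fix an integer $\kappa\ge g+2$,
depending only on $m$, such that
$$
|\ell_i(j)|\le M:=\kappa n\qquad(j\in J,\ 0\le i<m).
$$
For $\beta\in\{0,\dots,n-1\}^g$, define
$$
P_\beta(t)=\binom{t_1}{\beta_1}\cdots\binom{t_g}{\beta_g}
\prod_{i=0}^{m-1}\binom{\ell_i(t)+M}{2M+1}^2 .
$$
These polynomials are linearly independent. Their total degree is at most
$$
D=gn+2m(2M+1).
$$
The matrix $\cM(y)$ has its rows indexed by the pairs $(j,\lambda)$ with
$j\in J$ and $0\le\lambda<h$. It has
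$$
N=An^g
$$
columns, indexed by the pairs $(\beta,r)$ with $0\le r<A$. Writing
$[\ep^\lambda]$ for the coefficient of $\ep^\lambda$, its entries are
\begin{align}
\cM(y)_{(j,\lambda),(\beta,r)}
&=[\ep^\lambda]\,\frac1{r!}\frac{\dd^r}{\dd\ep^r}
\big(P_\beta(j+\ep v)F_j(y;\ep)\big)\notag\\
&=\binom{\lambda+r}r\,[\ep^{\lambda+r}]\,
P_\beta(j+\ep v)F_j(y;\ep).\label{eq:M}
\end{align}
They are linear forms in $y$ with coefficients in $\Q(\om)$. Note that
$\lambda+r<s$.

\begin{Proposition}\label{prop:rank}
Let $p>\max(2M+1,s+2)$ be a prime, let $\gp$ lie above $p$, and let $y$ be an
integer vector satisfying \eqref{eq:y}. Then $\cM(y)$ is $\gp$-integral, and
its rank modulo $\gp$ is at most $c_1\,p\,n^{g-1}$.
\end{Proposition}

\begin{proof}
The integrality is clear, as $p>2M+1$. We work over $\cO/\gp$ and write
$\partial_v$ for the derivative in the direction $v$. By
Lemma~\ref{lem:proj}, the column $(\beta,r)$ is the image of the polynomial
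$y_0\,\partial_v^r(P_\beta\Phi_p)/r!$ under the linear map
$$
U\longmapsto\big([\ep^\lambda]\,U(j+\ep v)\big)_{j,\lambda}.
$$
This polynomial lies in $\mathcal V_0+\dots+\mathcal V_{m-1}$, where
$\mathcal V_i$ is spanned by the products $U\ell_i^\nu$ with $\deg U\le D$ and
$0\le\nu<p$. The form $\ell_i$ is not zero modulo $\gp$, because $\ell_i(v)$
is a unit. Taking it as one of the coordinates, we see that
$\dim\mathcal V_i\le(D+p)(D+1)^{g-1}$. Since $D=O_m(n)$ and $n<p$, the result
follows.
\end{proof}

\section{Arithmetic lemmas}\label{sec:arith}

Let $\dd_L$ be the least common multiple of $1,\dots,L$, with $\dd_0=1$, and put
$$
\Lambda_s(L)=\prod_{i=1}^s\dd_{\lfloor L/i\rfloor}.
$$
Clearly $\Lambda_s(L')$ divides $\Lambda_s(L)$ when $L'\le L$. Chebyshev's
bound $\log\dd_L=O(L)$ gives
\begin{equation}\label{eq:Lambda}
\log\Lambda_s(L)=O(L\log s),
\end{equation}
with an absolute constant. Denominators of this kind are used in~\cite{Fi}.

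As in \cite[\S7]{Zu} and \cite[\S11]{KR}, we cut a product into ``bricks'' and
treat each of them separately. The argument by deletion of factors and
Legendre's formula follows that of~\cite[\S11]{KR}. For us a \emph{brick} with
parameters $u\in\Z$ and $L\ge0$ is either the polynomial $\binom{u+x}L$, or
its quotient by one of the factors $u+x-\nu$ with $0\le\nu<L$.

\begin{Lemma}\label{lem:brick}
The coefficients of $1,x,\dots,x^{s-1}$ in a brick belong to
$\Lambda_s(L)^{-1}\Z$. The sum of the absolute values of all its coefficients
is at most $2^{|u|+L}$.
\end{Lemma}

\begin{proof}
Let $r<s$. After multiplication by $L!$, the coefficient of $x^r$ is a sum of
products, each obtained from $u(u-1)\cdots(u-L+1)$ by deleting at most $s$
factors. Let $q$ be a prime and $e\ge1$. Among $L$ consecutive integers, at
least $\lfloor L/q^e\rfloor$ are multiples of $q^e$. Hence each product has
$q$-adic valuation at least
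$$
\sum_{e\ge1}\lfloor L/q^e\rfloor-\sum_{e\ge1}\min\big(s,\lfloor L/q^e\rfloor\big).
$$
The first sum is the valuation of $L!$. The second counts the pairs $(i,e)$
with $1\le i\le s$ and $iq^e\le L$, so it is the valuation of $\Lambda_s(L)$.
This proves the first assertion. For the second, the sum is at most
$$
\frac1{L!}\prod_{\nu=0}^{L-1}(|u|+\nu+1)=\binom{|u|+L}L\le2^{|u|+L}.\qedhere
$$
\end{proof}

\begin{Proposition}\label{prop:height}
Let $\Delta=\Lambda_s(2M+1)^{2m+g}$. The entries of $\Delta\cM(y)$ are linear
forms in $y$ with coefficients in $\cO$. If $n$ is large in terms of $m$ and
$s$, all the conjugates of these coefficients have absolute value at most
$\exp(c_2\,n\log s)$.
\end{Proposition}

\begin{proof}
For $j\in J$, the polynomial $P_\beta(j+\ep v)$ is a product of $2m+g$ bricks
with $|u|\le2M$ and $L\le2M+1$. In each of them, $x$ is $\ep$ times a power of
$\om$.

Consider a term $\pm\nu/(\nu+\om^i\ep)^2$ of $H_{\ell_i(j)}(\om^i\ep)$. The
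integer $\nu$ lies between $0$ and $\ell_i(j)$, so $|\nu-\ell_i(j)|\le M$.
Therefore $\nu+\om^i\ep$ is one of the linear factors of
$$
\binom{\ell_i(j)+\om^i\ep+M}{2M+1}
=\frac1{(2M+1)!}\prod_{\mu=-M}^M\big(\ell_i(j)+\mu+\om^i\ep\big).
$$
This binomial coefficient occurs twice in $P_\beta(j+\ep v)$. It follows that
$P_\beta(j+\ep v)/(\nu+\om^i\ep)^2$ is again a product of $2m+g$ such bricks.

The integrality now follows from \eqref{eq:F}, \eqref{eq:M} and
Lemma~\ref{lem:brick}. The same lemma bounds the conjugates by
$$
\Delta\cdot2^s\cdot mM^2\cdot2^{(2m+g)(4M+1)},
$$
and we conclude by \eqref{eq:Lambda}.
\end{proof}

\section{A zero lemma}\label{sec:zero}

We use the following special case of Philippon's zero estimate. Let
$\pi:\C^g\times\C\to\C^g$ be the first projection.

\begin{Lemma}[{\sc Philippon} {\cite[Th\'eor\`eme~2.1]{Ph}}]\label{lem:ph}
There is a constant $c_0$, depending only on $g$, with the following property.
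Let $\Sigma\subset\C^{g+1}$ be a finite set containing $0$, let
$\tilde v\in\C^{g+1}$ be non-zero, and let $T\ge0$ and $D_1\ge1$ be integers.
Let $P(t,x)$ be a non-zero polynomial of total degree at most $D_1$ in $t$ and
of degree at most $1$ in $x$. Suppose that
$$
P(z+\ep\tilde v)=O\big(\ep^{(g+1)T+1}\big)
$$
whenever $z$ is a sum of $g+1$ elements of $\Sigma$. Then there is a linear
subspace $Y\ne\C^{g+1}$ such that
$$
(T+1)^\chi\,\card\big((\Sigma+Y)/Y\big)\le c_0\,D_1^{\,g-\dim\pi(Y)},
$$
where $\chi=0$ if $\tilde v\in Y$, and $\chi=1$ otherwise.
\end{Lemma}

This is the theorem of~\cite{Ph} for the group
$\mathbb G_a^g\times\mathbb G_a\subset\mathbb P^g\times\mathbb P^1$, the
analytic subgroup $\C\tilde v$ and the bidegree $(D_1,1)$. The connected
algebraic subgroups are the linear subspaces $Y$. In the notation of that
paper, $\mathcal H(Y;D_1,1)\ge D_1^{\dim\pi(Y)}$, while the whole group has
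$\mathcal H=(g+1)D_1^gD_2$ in bidegree $(D_1,D_2)$.

\begin{Proposition}\label{prop:zero}
Suppose that $h\ge c_3A^g$ and that $n$ is large in terms of $m$ and $A$. Then
$\cM(y)$ has rank $N$ for every complex vector $y$ with $y_0\ne0$.
\end{Proposition}

\begin{proof}
We may assume that $y_0=1$, and we write $F_j(\ep)$ for $F_j(y;\ep)$. Suppose
that the columns are linearly dependent. Then there are polynomials
$U_0,\dots,U_{A-1}$ of degree at most $D$, not all zero, such that
$$
\sum_{r=0}^{A-1}\frac{\dd^r}{\dd\ep^r}\big(U_r(j+\ep v)F_j(\ep)\big)=O(\ep^h)
\qquad(j\in J).
$$
Leibniz's formula turns this into
\begin{equation}\label{eq:rel}
\sum_{r=0}^{A-1}V_r(j+\ep v)\,F_j^{(r)}(\ep)=O(\ep^h)\qquad(j\in J),
\end{equation}
with polynomials $V_r$ of degree at most $D$ that do not depend on $j$. If
$r_0$ is the largest index with $U_{r_0}\ne0$, then $V_{r_0}=U_{r_0}$, and
$V_r=0$ for $r>r_0$. We shall eliminate the $F_j$ in the manner of Siegel and
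Shidlovsky, with translations in place of derivatives.

\medskip\noindent
\emph{Step 1: a function that interpolates the $F_j$.}
Let $\psi=\Gamma'/\Gamma$ and $\theta(X,x)=\psi(1+X)+x\psi'(1+X)$. Then
\begin{equation}\label{eq:theta}
\theta(X,x)-\theta(X-1,x)=\frac1X-\frac x{X^2}.
\end{equation}
For $X=u+x$ the right-hand side equals $u/(u+x)^2$. By \eqref{eq:H}, we get
$\theta(u+x,x)=\theta(x,x)+H_u(x)$ for $u\in\Z$. Consequently the meromorphic
function
$$
\Psi(t,x)=\sum_{i=0}^{m-1}\gamma_i\,\theta\big(\ell_i(t),\om^ix\big)
$$
satisfies, for $j\in\Z^g$ and small $\ep\ne0$,
\begin{equation}\label{eq:Psi}
\Psi(j+\ep v,\ep)=F_j(\ep)+\eta(\ep),
\end{equation}
where $\eta$ is holomorphic at $0$ and does not depend on $j$. Put
$$
\partial=\partial_v+\frac{\partial}{\partial x},\qquad
G(t,x)=\sum_{r=0}^{A-1}V_r(t)\,\partial^r\Psi(t,x).
$$

\medskip\noindent
\emph{Step 2: elimination.}
Let $\sigma$ be the operator of translation of $t$ by $e_1=(1,0,\dots,0)$, and
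let $V=(V_0,\dots,V_{A-1})$. Let $\rho$ be the least integer such that
$V,\sigma V,\dots,\sigma^\rho V$ are linearly dependent over $\C(t)$. We have
$1\le\rho\le A$. Cramer's rule provides an operator
$$
\mathcal L=\sum_{\nu=0}^\rho W_\nu(t)\,\sigma^\nu\qquad\text{with}\qquad
\mathcal LV=0,
$$
where the $W_\nu$ are polynomials of degree at most $AD$ and $W_\rho\ne0$.
Since $\mathcal LV=0$, we have
$$
\mathcal LG=\sum_{\nu,r}W_\nu\cdot(\sigma^\nu V_r)\cdot
\partial^r(\sigma^\nu\Psi-\Psi).
$$
By \eqref{eq:theta}, each $\partial^r(\sigma^\nu\Psi-\Psi)$ is a linear
combination, with constant coefficients, of fractions $(\ell_i(t)+\mu)^{-b}$
and $x(\ell_i(t)+\mu)^{-b}$. Here $1\le b\le A+1$, and $\mu$ is an integer
bounded in terms of $m$ and $A$. These fractions have a common denominator
$Q(t)$ that depends only on $m$ and $A$. Hence
$$
P=Q\cdot\mathcal LG
$$
is a polynomial of degree at most $1$ in $x$. Its degree in $t$ is at most
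$(A+1)D+\deg Q$, which for large $n$ is at most $D_1:=c_4An$.

Let $n\ge A$ and $j\in\{0,\dots,(g+1)n\}^g$, so that $j+\nu e_1\in J$ for
$0\le\nu\le\rho$. By \eqref{eq:Psi} and \eqref{eq:rel},
$$
(\sigma^\nu G)(j+\ep v,\ep)
=\sum_r(\sigma^\nu V_r)(j+\ep v)\,\eta^{(r)}(\ep)+O(\ep^h).
$$
Multiply by $W_\nu(j+\ep v)$ and sum over $\nu$. The terms containing $\eta$
cancel, again because $\mathcal LV=0$. Therefore
\begin{equation}\label{eq:zeros}
P(j+\ep v,\ep)=O(\ep^h)\qquad\big(j\in\{0,\dots,(g+1)n\}^g\big).
\end{equation}

\medskip\noindent
\emph{Step 3: $P$ is not zero.}
The operator $(\sigma-1)^{D+1}$ annihilates $V$. Divide it on the right by
$\mathcal L$ in the ring of difference operators with coefficients in $\C(t)$.
The remainder has order less than $\rho$ and annihilates $V$, so it is zero.
If $P$ were zero, we would thus have
\begin{equation}\label{eq:diff}
(\sigma-1)^{D+1}G=0 .
\end{equation}

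Consider the hyperplanes $t_1=\mu$ with $\mu\in\Z$. Only the term $i=0$ of
$\Psi$ can have a pole along one of them, since no other $\ell_i$ is
proportional to $t_1$. For that term,
$$
\partial^r\theta(t_1,x)=(r+1)\psi^{(r)}(1+t_1)+x\,\psi^{(r+1)}(1+t_1).
$$
This has no pole along $t_1=\mu$ if $\mu\ge0$, and a pole of order exactly
$r+2$ if $\mu<0$. So $G$ has no pole along $t_1=\mu$ for $\mu\ge0$, and it has
one for every $\mu<0$ such that $t_1-\mu$ does not divide $V_{r_0}$. There is
consequently a largest integer $\mu_0$ such that $G$ has a pole along
$t_1=\mu_0$. The functions $\sigma^\nu G$ with $\nu\ge1$ have no pole along
that hyperplane, which contradicts \eqref{eq:diff}.

\medskip\noindent
\emph{Step 4: counting the zeros.}
By \eqref{eq:zeros} and Step~3, Lemma~\ref{lem:ph} applies with
$$
\Sigma=\{0,\dots,n\}^g\times\{0\},\qquad\tilde v=(v,1),\qquad
T=\Big\lfloor\frac{h-1}{g+1}\Big\rfloor .
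$$
Let $Y$ be the subspace that it provides, and put $\tau=g-\dim\pi(Y)$. The
group
$$
\Omega=\{j\in\Z^g:(j,0)\in Y\}
$$
is contained in $\pi(Y)$. Its rank is therefore $g-\tau'$ for some
$\tau'\ge\tau$. We can choose $\tau'$ vectors of the standard basis of $\Z^g$
that are independent modulo $\Omega$, whence
$\card((\Sigma+Y)/Y)\ge n^{\tau'}$. As $T+1\ge h/(g+1)$, we obtain
\begin{equation}\label{eq:count}
\Big(\frac h{g+1}\Big)^\chi n^{\tau'-\tau}\le c_0(c_4A)^g .
\end{equation}

Take $c_3=(g+1)c_0c_4^g+1$. Then \eqref{eq:count} forces $\chi=0$, that is,
$(v,1)\in Y$. For $n>c_0(c_4A)^g$ it also forces $\tau'=\tau$. This means that
$\Omega$ spans $\pi(Y)$, so that $\pi(Y)$ is defined over $\Q$. But $\pi(Y)$
contains $v$, whose coordinates are linearly independent over $\Q$. Hence
$\pi(Y)=\C^g$, and $\Omega$ has rank $g$. Thus $Y$ contains both
$\C^g\times\{0\}$ and $(v,1)$, which is impossible because $Y\ne\C^{g+1}$.
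\end{proof}

\section{Proof of Theorem~\ref{thm:ap}}\label{sec:proof}

Let $d+1$ be the dimension to be estimated. It is at least $1$, so by
decreasing $c(m)$ we may assume that $s\ge2c_3$. Put
$$
A=\big\lfloor(s/2c_3)^{1/g}\big\rfloor,\qquad h=c_3A^g .
$$
Then $A\ge1$ and $A+h\le s$.

Choose a basis $\xi_0=1,\xi_1,\dots,\xi_d$ of the space in question, and
representatives $(\xi_{i,p})_{p\in\cP}$ with $\xi_{0,p}=1$. There are integers
$b\ge1$ and $b_{k,i}$ such that, for all sufficiently large $p\in\cP$,
\begin{equation}\label{eq:basis}
b\,B_{p-k}\equiv\sum_{i=0}^db_{k,i}\,\xi_{i,p}\pmod p\qquad(k\in\cK).
\end{equation}
All these data are now fixed. We let $X$ tend to infinity through values for
which $\sum_{p\in\cP,\,p\le X}\log p\ge\delta X/2$, and we put
\begin{equation}\label{eq:n}
n=\Big\lceil\frac{2c_1(d+1)X}A\Big\rceil,\qquad
\Pi=\prod_{\substack{p\in\cP\\ 2M+1<p\le X}}p .
\end{equation}
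Then $n$ tends to infinity. For large $X$, every prime factor of $\Pi$
satisfies \eqref{eq:basis} and exceeds both $s+2$ and $2m$. By Chebyshev's
bound,
\begin{equation}\label{eq:Pi}
\log\Pi\ge\frac{\delta X}2-c_5\,n .
\end{equation}

\medskip\noindent
\emph{Choice of $y$.}
The vectors $(u_0,\dots,u_d)\in\Z^{d+1}$ such that
$$
u_i\equiv u_0\,\xi_{i,p}\pmod p\qquad(1\le i\le d,\ p\mid\Pi)
$$
form a lattice of index $\Pi^d$. It contains a vector with
$$
u_0\ne0\qquad\text{and}\qquad\max_i|u_i|\le\Pi^{d/(d+1)} .
$$
Indeed, this is obvious if $\Pi=1$. If $\Pi>1$, Minkowski's theorem gives a
non-zero vector satisfying the inequality. If $u_0$ were zero, all the $u_i$
would be multiples of $\Pi$, hence zero.

Put $y_0=bu_0$ and $y_k=\sum_ib_{k,i}u_i$ for $k\in\cK$. Then $y_0\ne0$, and
by \eqref{eq:basis} the congruences \eqref{eq:y} hold for every $p\mid\Pi$.
By Propositions~\ref{prop:height} and~\ref{prop:zero}, the matrix
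$\Delta\cM(y)$ has a non-zero minor $\Theta\in\cO$ of order $N$. We estimate
its norm $\mathrm N(\Theta)$ from $\Q(\om)$ to $\Q$ in two ways.

\medskip\noindent
\emph{Upper bound.}
Hadamard's inequality and Proposition~\ref{prop:height}, applied to each of
the $g$ conjugates of $\Theta$, give
\begin{equation}\label{eq:upper}
\frac{\log|\mathrm N(\Theta)|}{gN}\le\frac d{d+1}\log\Pi+c_2\,n\log s+O(\log n),
\end{equation}
where the implied constant does not depend on $X$.

\medskip\noindent
\emph{Lower bound.}
Let $p\mid\Pi$ and let $\gp$ lie above $p$. By Proposition~\ref{prop:rank} and
\eqref{eq:n}, the rank of $\Delta\cM(y)$ modulo $\gp$ is at most
$$
c_1Xn^{g-1}\le\frac N{2(d+1)} .
$$
The theory of elementary divisors over the local ring $\cO_\gp$ shows that the
$\gp$-adic valuation of $\Theta$ is at least $N-N/(2d+2)$. Since $p\nmid2m$,
the prime $p$ is unramified, and the norms of the ideals $\gp$ above it have
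product $p^g$. Hence
\begin{equation}\label{eq:lower}
\frac{\log|\mathrm N(\Theta)|}{gN}\ge\Big(1-\frac1{2(d+1)}\Big)\log\Pi .
\end{equation}

\medskip\noindent
\emph{Conclusion.}
Together, \eqref{eq:upper} and \eqref{eq:lower} yield
$$
\log\Pi\le2(d+1)\big(c_2\,n\log s+O(\log n)\big).
$$
We insert \eqref{eq:Pi}, divide by $n$, and let $X$ tend to infinity. As $X/n$
tends to $A/(2c_1(d+1))$, we obtain
$$
\frac{\delta A}{4c_1(d+1)}\le2c_2(d+1)\log s+c_5 .
$$
Therefore $(d+1)^2\ge\delta A/(c_6\log s)$. Since
$A\ge\frac12(s/2c_3)^{1/g}$, Theorem~\ref{thm:ap} is proved.\qed

\section{Perspectives}\label{sec:persp}

\subsection{The remaining weights}
Theorem~\ref{thm:weights} falls short of Conjecture~\ref{conj} by finitely
many weights, and we have not computed a value of $w_0$. The small weights are
of a different nature. The space $\cZ_{\cA,5}$ is spanned by $Z(5)$, so in
that weight the conjecture concerns a single element, whereas
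Theorem~\ref{thm:ap} never says which $Z(k)$ is non-zero. The two assertions
$Z(3)Z(5)\ne0$ and $Z(7)\ne0$ would give the whole conjecture, because every
$w\ge8$ is a sum of $3$'s and $5$'s.

\subsection{The dependence on the modulus}
The exponent $1/g$ in Theorem~\ref{thm:ap} comes from the condition
$h\ge c_3A^g$ in Proposition~\ref{prop:zero}. That condition is due to
Step~2, where the degrees are multiplied by about $A$. A count of rows and
columns suggests that a condition of the form $h\ge cA$, with $c$ depending
only on $m$, might be enough. The proof of Section~\ref{sec:proof} would then
give a dimension at least of order $\sqrt{\delta s/\log s}$ in every
progression. We have not proved this.

\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{Ba} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and
non-Wieferich primes}, arXiv:2612.09531 (2026).

\bibitem{BR} K. Ball and T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de
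valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. {\bf146}
(2001), 193--207.

\bibitem{Fi} S. Fischler, \emph{Linear independence of odd zeta values using
Siegel's lemma}, arXiv:2109.10136 (2021).

\bibitem{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \emph{Many more
odd zeta values are irrational}, arXiv:2611.16156 (2026).

\bibitem{FSZ} S. Fischler, J. Sprang and W. Zudilin, \emph{Many odd zeta
values are irrational}, Compos. Math. {\bf155} (2019), 938--952.

\bibitem{Ho} M. E. Hoffman, \emph{Quasi-symmetric functions and mod $p$
multiple harmonic sums}, Kyushu J. Math. {\bf69} (2015), 345--366.

\bibitem{KZ} M. Kaneko and D. Zagier, \emph{Finite multiple zeta values}, to
appear in the Proceedings of the 17th MSJ-SI Conference on Modular Forms and
Multiple Zeta Values.

\bibitem{KR} C. Krattenthaler and T. Rivoal, \emph{Hyperg\'eom\'etrie et
fonction z\^eta de Riemann}, Mem. Amer. Math. Soc. {\bf186} (2007), no.~875.

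\bibitem{LY} L. Lai and P. Yu, \emph{A note on the number of irrational odd
zeta values}, Compos. Math. {\bf156} (2020), 1699--1717.

\bibitem{Ma} T. Matsusaka, \emph{One of the numbers $Z_\cA(3)$ and $Z_\cA(5)$
is non-zero}, arXiv:2611.36287 (2026).

\bibitem{MS} T. Matsusaka and S. Seki, \emph{Some results on naive
transcendence in the ring of integers modulo infinitely large primes},
arXiv:2604.25566 (2026).

\bibitem{Qu} \emph{More than one quarter of primes are non-Wolstenholme},
preprint, arXiv:2612.34727 (2026).

\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes
alg\'ebriques commutatifs}, Bull. Soc. Math. France {\bf114} (1986), 355--383;
\emph{Errata et addenda}, ibid. {\bf115} (1987), 397--398.

\bibitem{Se} S. Seki, \emph{Regular primes, non-Wieferich primes, and finite
multiple zeta values of level $N$}, Integers {\bf24} (2024), A22.

\bibitem{Tu} Tuma, \emph{Quantitative avoidance of rational values by finite
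zeta residues: Pole cancellation, reflection and Schur complements in a
determinant method}, preprint (2026), doi:10.5281/zenodo.24615455.

\bibitem{Zu} W. Zudilin, \emph{Arithmetic of linear forms involving odd zeta
values}, J. Th\'eor. Nombres Bordeaux {\bf16} (2004), 251--291.

\end{thebibliography}
\end{document}
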